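\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Nil}{\mathrm{Nil}_3}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Alexandrov problem for tori in the Heisenberg space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Heisenberg space contains no embedded torus of constant mean curvature, whatever the value of the mean curvature. The same holds for Alexandrov embedded tori. In particular, the rotational spheres are its only closed embedded surfaces of constant mean curvature and genus at most one.
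\end{abstract}

\maketitle

\section{Introduction}

In the euclidean space $\R^3$ a closed embedded surface of constant mean curvature is a round sphere. Alexandrov proved this by reflecting the surface in a moving plane. His argument needs only that the surface be {\em Alexandrov embedded}, that is, that its immersion extend to an immersion of a compact $3$-manifold which it bounds. The tori of Wente show that some hypothesis of this kind is necessary.\\

The same question can be asked in the homogeneous $3$-manifolds that fiber over a surface of constant curvature. In these spaces a first order condition can still be integrated explicitly, as Montaldo and Onnis did in \cite{MO} for the surfaces of the Berger sphere that meet the fibers at a constant angle. Global uniqueness is much harder, because the Berger spheres, the Heisenberg space $\Nil$ and $\widetilde{\mathrm{SL}}_2(\R)$ have no reflections.\\

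The uniqueness of the rotational spheres among closed surfaces of constant mean curvature was proved: for embedded surfaces in $\mathbb H^2\times\R$ by Hsiang--Hsiang (\cite{HH}); for surfaces of genus zero by Abresch--Rosenberg (\cite{AR}); for stable surfaces in $\Nil$ by Espinar--Mira (\cite{EM}); for $C^2$ surfaces in the sub-Riemannian Heisenberg group by Ritor\'e--Rosales (\cite{RR}). Fern\'andez and Mira \cite[Section~4.5]{FM} recorded, as one of the main open problems of the theory, the conjecture that it holds for embedded surfaces in $\Nil$, in $\widetilde{\mathrm{SL}}_2(\R)$ and in the hemispheres of the Berger spheres. Tori are the first test. Liu and Ma \cite{LM} have recently disproved the conjecture in some Berger hemispheres by means of rotational tori, and they point out that a torus in $\Nil$ could not be rotational.\\

In this paper we settle the case of genus one in the Heisenberg space. We regard $\Nil(\tau)$, $\tau>0$, as $\C\times\R$ with the product and the left invariant metric
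$$
(w,u)(w',u')=(w+w',\,u+u'-\tau\im(\bar w w')),\qquad |dw|^2+\eta^2,\quad \eta=du+\tau\im(\bar w\,dw).
$$
For $\tau=0$ this is $\R^3$. No symmetry and no restriction on the mean curvature are assumed in the following result.\vspace{3mm}

\noindent{\bf Theorem~\ref{main}.} {\em There is no Alexandrov embedded torus of constant mean curvature in $\Nil(\tau)$. Consequently, a closed Alexandrov embedded surface of constant mean curvature and genus at most one is a rotational sphere.}\vspace{3mm}

The conjecture remains open for higher genus, and we do not treat $\widetilde{\mathrm{SL}}_2(\R)$.\\

To a torus we attach algebraic data and an integer $\iota$, and we show that $\iota\geq2$. We then unwrap the torus to a cylinder and deform it, together with the ambient metric, until $\tau$ tends to $0$. The deformation preserves $\iota$ and the Alexandrov embeddedness. In $\R^3$ the cylinder must be an unduloid, and this forces $\iota\leq1$.

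The algebraic description of tori goes back to Pinkall--Sterling \cite{PS} and Hitchin \cite{Hi}. Families of flat connections for surfaces in $\Nil$ appear in \cite{Be,DIK}; ours is suggested by the sister surfaces of Daniel \cite{Da}. The idea of deforming Alexandrov embedded cylinders through their spectral data is due to Hauswirth--Kilian--Schmidt \cite{HKS}, who used it in the round sphere. The new feature here is an arc of the spectral circle, of length $2\arctan(\tau/H)$, on which the structure group is not compact. Our main task is to shrink this arc while the cylinder stays closed.

\section{Constant mean curvature cylinders}

After a homothety, a mean curvature $H>0$ and the constant $\tau$ can be written as
$$
H=\cos(\omega/2),\qquad \tau=\sin(\omega/2),\qquad \omega\in[0,\pi).
$$
We put $c=H-i\tau$. In the positive orthonormal frame dual to $(\re dw,\im dw,\eta)$, the non zero covariant derivatives are
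$$
\nabla_{E_1}E_2=-\nabla_{E_2}E_1=-\tau E_3,\quad \nabla_{E_1}E_3=\nabla_{E_3}E_1=\tau E_2,\quad \nabla_{E_2}E_3=\nabla_{E_3}E_2=-\tau E_1.
$$
For an immersion $X=(w,u)$ of the plane of $z=x+iy$, let $P=w_z$, $Q=(\bar w)_z$ and $R=\eta(X_z)$. Then $X$ is conformal, with mean curvature $H$ in the direction of $X_x\times X_y$, if and only if $PQ+R^2=0$ and
\begin{equation}\label{cmc}
P_{\bar z}=(\bar Q)_z=cR\bar Q-\bar c\bar RP,\qquad R_{\bar z}=\frac c2\,(|P|^2-|Q|^2).
\end{equation}
These equations combine $\nabla_{\bar z}X_z=\frac H2X_x\times X_y$ with the integrability conditions. Thus a nowhere zero solution determines $X$, which we normalize by $X(0)=(0,0)$.

Let $\lambda=e^{i\theta}\in\C^*$ and $\Lambda=\lambda^2$. For a function $f$ of $\lambda$, we denote by $f^*$ the conjugate of its value at $1/\bar\lambda$. The symbols $f(0)$, $f(\omega)$, $f'$ and the word {\em real}, applied to a point, always refer to the variable $\theta$. Zeros are counted modulo $\theta\mapsto\theta+\pi$. We put
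$$
\rho=\sin\theta\,\sin(\theta-\omega),\qquad (f\,|\,g)=\begin{pmatrix}f&g\\-\rho g^*&f^*\end{pmatrix}.
$$
These matrices form a real algebra. Note that $\rho<0$ on $(0,\omega)$ and $\rho>0$ on $(\omega,\pi)$. Let
\begin{equation}\label{conn}
A=(i\alpha\,|\,\beta),\qquad \alpha=\sin\theta\,(\lambda cR\,dz+\lambda^{-1}\bar c\bar R\,d\bar z),\qquad \beta=\lambda P\,dz+\lambda^{-1}\bar Q\,d\bar z.
\end{equation}
The first row of $dA+A\wedge A$ is $(i\,d\alpha-\rho\,\beta\wedge\beta^*,\ d\beta+2i\alpha\wedge\beta)$. Comparing powers of $\lambda$, we see that $A$ is flat if and only if \eqref{cmc} holds. We denote by $F=(F_1\,|\,F_2)$ the solution of $dF=FA$ which is the identity at $z=0$. At $\theta=0$ it equals $(1\,|\,w)$.

A matrix has {\em order at most $n$} if, after conjugation by $\diag(\lambda,1)$, it is $O(\lambda^n)$ at $\lambda=\infty$. For $n\geq1$, let $V_n$ be the space of the matrices $\xi=(ia\,|\,b)$, where $a=a^*$ is a combination of $\lambda^n,\lambda^{n-2},\dots,\lambda^{-n}$ and $b$ is a combination of $\lambda^{n-1},\lambda^{n-3},\dots,\lambda^{1-n}$. Its real dimension is $3n+1$. We write
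$$
D=\det\xi=a^2+\rho\,bb^*=\sum_{|j|\leq n}D_j\Lambda^j .
$$
Since $\rho>0$ on $(\omega,\pi)$, a bound on $D$ gives a bound on $\xi$, locally uniformly in $\omega\in[0,\pi)$. We call $\xi$ a {\em potential of degree $n$} if $D_n=0$ and $D_{n-1}\neq0$. A {\em root} of $\xi$ is a common zero of $a$, $b$ and $b^*$.

The trace free Laurent series at $\lambda=\infty$, with even diagonal and odd off-diagonal entries, are the direct sum of two real Lie algebras. The first consists of the series of order at most $0$. The second consists of the Laurent polynomials $(ia\,|\,b)$ with $a=a^*$ and $a(0)=0$. Let $\Pi$ be the projection onto the second. By the Adler--Kostant--Symes construction (see \cite{BFPP}), the vector fields
\begin{equation}\label{flows}
\xi\mapsto[\xi,\Pi(\gamma\lambda^{2k-n}\xi)],\qquad \gamma\in\C,\quad k\geq1,
\end{equation}
are tangent to $V_n$ and commute. They preserve $D$, $a(0)$ and $a(\omega)$. For $k=1$ they give a solution $\xi(z)$ of
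\begin{equation}\label{lax}
d\xi=[\xi,A],\qquad A=\Pi(\lambda^{2-n}\xi\,dz),
\end{equation}
and $A$ is flat. It has the form \eqref{conn}, where $cR/2i$, $P$, $Q$ are the leading coefficients of $a$, $b$, $b^*$, and $D_n=-c^2(PQ+R^2)/4$. Hence a potential $\xi$ generates a conformal immersion $X_\xi$ of $\C$ with mean curvature $H$. Multiplication of $\xi$ by an even or odd Laurent polynomial $f=f^*$ only rescales $z$ by a complex constant. In particular, roots can be divided out.

\begin{proposition}\label{finite}
Every immersed torus of mean curvature $H$ is congruent to $X_\xi$ for a potential such that $\xi(z)$ has the periods of the torus.
\end{proposition}
\begin{proof}
Conjugation by $\diag(\sin\theta,1)$ turns \eqref{conn} into a function of $\Lambda$, whose $dz$ part is regular at $\Lambda=0$ and whose $d\bar z$ part is regular at $\Lambda=\infty$. In this gauge consider the doubly periodic trace free solutions of $d\xi=[\xi,A]$. Non zero solutions exist for each $\Lambda\in\C^*$, since the two monodromies commute. Near any point of the Riemann sphere, one half of the equation is a holomorphic family of elliptic operators on the torus, and the other half is meromorphic. So the spaces of solutions form, off a finite set, a holomorphic vector bundle which extends to the sphere. Take a non zero section with a pole only at $\infty$, multiply it by $\rho$ and undo the gauge. Its real or imaginary part is a non zero solution $\xi$ with values in some $V_n$. We take $n$ minimal.

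After conjugation by $\diag(\lambda,1)$ we have $\xi=\lambda^n(\xi_0+\Lambda^{-1}\xi_1+\cdots)$, and the $dz$ part of $A$ is $\Lambda A_1+A_0+\cdots$, with
$$
A_1=\begin{pmatrix}cR/2&P\\c^2Q/4&-cR/2\end{pmatrix},\qquad A_0=\begin{pmatrix}-cR/2&0\\-Q\cos\omega/2&cR/2\end{pmatrix}.
$$
The matrix $\xi_0$ commutes with $A_1$, and both solve the same $\bar\partial$-equation. So $\xi_0$ is a constant multiple of $A_1$. Rescaling $z$ we get $\xi_0=A_1$, hence \eqref{lax} and $D_n=0$. The next coefficient gives $(A_1)_z=[A_1,A_0-\xi_1]$. Using $[[A_1,B],A_1]=2\tr(A_1B)A_1$, we find
\begin{equation}\label{hopf}
D_{n-1}=-\tr(A_1\xi_1)=\frac c2\,Pg_z-iH\tau R^2,
\end{equation}
where the Gauss map $g=R/P$ is a smooth map into the sphere. On the other hand \eqref{cmc} gives $g_{\bar z}=\bar P\,(c\,(1+|g|^4)/2+\bar c\,|g|^2)$, so that
$$
|g_{\bar z}|\geq \tfrac H2\,|P|\,(1+|g|^2)^2=\tfrac H2\,(|P|+|Q|)(1+|g|^2).
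$$
If $D_{n-1}=0$, then $|g_z|=2H\tau|P||g|^2\leq\tau|g_{\bar z}|$. Thus $g$ would be a local diffeomorphism from a torus to a sphere, which is absurd.
\end{proof}

In the rest of this section $\omega>0$. A {\em fiber} is the set of all potentials in $V_n$ with given $D$, $a(0)$ and $a(\omega)$. These data lie in the manifold defined by $D(0)=a(0)^2$, $D(\omega)=a(\omega)^2$. A connected component of a fiber is a {\em regular torus} if none of its elements has a root.

\begin{lemma}\label{torus}
A regular torus $\T$ is a torus on which \eqref{lax} acts by translations. It varies smoothly under any small change of $\omega$, $D$, $a(0)$, $a(\omega)$ which respects the above relations.
\end{lemma}
\begin{proof}
The values $a(0)$ and $a(\omega)$ can be varied freely. A variation of $\xi$ with $\dot a=\rho f$ has $\dot D=\rho\,(2af+b^*\dot b+b\dot b^*)$. The bracket defines a surjective bundle map
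$$
\mathcal O(n-2)\oplus\mathcal O(n-1)^2\to\mathcal O(2n-2)
$$
on the sphere of $\Lambda$. Its kernel has degree $n-2$, and both summands of the kernel have degree at most $n-1$, hence at least $-1$. So the map is onto on sections, and $\xi\mapsto(D,a(0),a(\omega))$ is a submersion along $\T$. It is also proper. This proves the second claim and shows that $\dim\T=n$.

Consider the fields \eqref{flows} with $2k\leq n$, where $\gamma$ is imaginary if $2k=n$, and the field $[\xi,(i\,|\,0)]$. They span an abelian Lie algebra of dimension $n$. If $\Pi(f\xi)+t\,(i\,|\,0)$ commutes with $\xi$, it equals $\tilde f\xi$ for a Laurent polynomial $\tilde f=\tilde f^*$, and $f-\tilde f=O(\lambda^{-n})$. For the functions $f$ just described this forces $f=\tilde f=0$ and $t=0$. So $\R^n$ acts locally freely, hence transitively, on $\T$.
\end{proof}

By {\em spectral data} we mean the determinant $D$ of a potential of degree $n$, a number $L\in\C^*$ and two holomorphic functions $C=C^*$, $S=S^*$ on $\C^*$, with $C$ and $\lambda^nS$ even, such that
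\begin{equation}\label{data}
\begin{gathered}
C^2+DS^2=1,\qquad C(0)=1,\qquad S(0)=0,\\
C+i\nu S=\pm\exp\big(iL\lambda^{2-n}\nu+O(\lambda^{-1})\big)\quad\text{at }\lambda=\infty,\qquad \nu=\sqrt D.
\end{gathered}
\end{equation}
The components of $\{D>0\}$ and of $\{D<0\}$ in $[0,\omega]$ are the {\em bands} and the {\em gaps}. On $[0,\omega]$ we have $a^2\geq D$, so $\hat\nu=\operatorname{sign}(a)\sqrt{\max(D,0)}$ is continuous. Let $\hat C=\max(-1,\min(1,C))$. We define a continuous function $r$ on $[0,\omega]$ and a number $m$ by
$$
e^{ir}=\hat C+i\hat\nu S,\qquad r(0)=0,\qquad m=a(0)S'(0).
$$
Then $m^2=-C''(0)$, and $m=r'(0)$ if $D(0)\neq0$.

\begin{lemma}\label{period}
\begin{itemize}
\item[(i)] If $\xi$ has no roots, $\xi(L)=\xi$ and $w(L)=0$, then $F(L)=C+S\xi$ for some spectral data $(D,C,S,L)$.
\item[(ii)] Given spectral data, every potential with determinant $D$ satisfies $F(L)=C+S\xi$ and $X_\xi(z+L)=X_\xi(z)+(0,Z)$, where
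\begin{equation}\label{Z}
2HZ=m+\frac{r(\omega)}{\sin\omega}.
\end{equation}
The quantities $r$, $m$, $Z$ are constant on each component of a fiber.
\end{itemize}
\end{lemma}
\begin{proof}
The matrix $G=F^{-1}\exp(z\lambda^{2-n}\xi)$ solves $dG=(\lambda^{2-n}\xi(z)\,dz-A)\,G$, so it has order at most $0$.

In (i), $F(L)$ commutes with $\xi$. Hence it equals $C+S\xi$, and $S$ is holomorphic because $\xi$ has no roots. Also $G(L)=g_1+g_2\xi$ with $g_2=O(\lambda^{-n})$, so its eigenvalues are $\pm1+O(\lambda^{-1})$. This gives \eqref{data}.

In (ii), \eqref{data} shows that $F(L)^{-1}(C+S\xi)$ has order at most $0$. It has the form $(f\,|\,g)$, so $f$ is constant and $g=0$ by Liouville's theorem. At $\theta=0$ we read that $f=1$ and $w(L)=0$. Therefore $\xi(L)=\xi$, and the period of $X_\xi$ is the vertical translation by $Z=\int_0^L\big(\eta-\tau\im(\bar w\,dw)\big)$.

Differentiate $F(L)=C+S\xi$ at $\theta=0$. The upper left entry of $\int_0^L F\,(\partial_\theta A)F^{-1}$ gives
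$$
m=\int_0^L\big(2\re(cR\,dz)-\sin\omega\,\im(\bar w\,dw)\big).
$$
On $[0,\omega]$ we have $|F_1|\geq1$, so $F_1$ has a continuous argument on $\C\times[0,\omega]$. It is $0$ at $\theta=0$ and $\int_0^z\alpha$ at $\theta=\omega$. The function $(C+iaS)e^{-ir}$ has positive real part and equals $1$ at both ends. Hence $r(\omega)=2\sin\omega\int_0^L\re(\bar cR\,dz)$, and \eqref{Z} follows from $\sin\omega=2H\tau$. Finally, $r$ depends continuously on $\xi$ and its cosine does not depend on $\xi$.
\end{proof}

Continue $\hat\nu$ analytically from a band to the next one, along a path in $|\lambda|<1$ close to the circle. If the result is $-\hat\nu$, we say that there is a {\em reversal} between the two bands. We define
$$
\iota(\xi)=\#\{\text{zeros of $D$ of odd order in }0<|\Lambda|<1\}+\#\{\text{reversals}\}.
$$
We call $D$ {\em generic} if its zeros are simple and $D(0)D(\omega)\neq0$. In this case a gap is reversed exactly when $a$ has the same sign on its two sides.

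The integer $\iota$ does not decrease under small perturbations. In fact, a zero of odd order leaves such a zero nearby. The discrepancy along the path of a reversal also persists, so it leaves a reversal or a zero of odd order between that path and the circle.

\begin{proposition}\label{two}
Let $\xi$ be a potential without roots. If $\xi(z)$ and $X_\xi$ are periodic with respect to a lattice, then $\iota(\xi)\geq2$.
\end{proposition}
\begin{proof}
Suppose that $\iota\leq1$. Let $\mathcal R$ be the double cover of $|\Lambda|<1$ on which $\lambda^n\nu$ is single valued, and let $\sigma$ be its involution. It is branched at the point $o$ over $\Lambda=0$ and at most at one other point. So it is a disc or an annulus.

Let $L_1,L_2$ generate the lattice, and put $U_j=\log|C_j+i\nu S_j|$. These functions are odd under $\sigma$ and harmonic off $o$. At $o$ they are the real parts of simple poles whose residues are independent over $\R$. On the boundary they vanish where $D>0$, and have zero normal derivative where $D<0$.

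Let $B$ be the set of boundary points over the bands at which $\nu=\hat\nu$. Along $B$ the normal derivative of $U_j$ is $r_j'$, up to a fixed sign. If $D(0)\neq0$, let $p\in B$ lie over $\theta=0$ and put $\mu=\sin\omega\,\delta_p+d\theta|_B$. Since the vertical periods vanish, \eqref{Z} says that
\begin{equation}\label{moment}
\int\partial_NU_j\,d\mu=0,\qquad j=1,2.
\end{equation}
If $D(0)=0$, this zero is simple because $\xi$ has no roots. Then a point $p$ over it is a smooth boundary point of the double of $\mathcal R$ across the gaps, with local coordinate $\sqrt\theta$. As $\nu S_j=O(|\theta|^{3/2})$, \eqref{moment} holds with $\mu=\delta_p$.

In each case there is a boundary arc or circle $J$ whose interior carries $\mu$ and is disjoint from the interior of $\sigma J$. For $\mu=\delta_p$ this is clear. Otherwise, if $\mathcal R$ is an annulus there is no reversal, and $B$ lies on one boundary circle. If $\mathcal R$ is a disc, its boundary is $\{\theta\in\R/2\pi\Z\}$, and we may assume that $B\subset[0,\theta_0]\cup[\theta_0+\pi,\omega+\pi]$ for some $\theta_0\in(0,\omega]$. We take $J=[\theta_0-\pi,\theta_0]$.

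Let $v$ be the Poisson integral of $\mu-\sigma_*\mu$ for the above mixed boundary conditions. By \eqref{moment} and Green's formula, $dv(o)=0$. Also $v(o)=0$, since $v$ is odd. Thus at least four sectors of alternating sign meet at $o$. We now argue as in the theorem of Rad\'o and Kneser. By the maximum principle, each component of $\{v>0\}$ contains a one-sided neighborhood of an interior point of $J$. The same holds for $\{v<0\}$ and $\sigma J$. Embed the closure of $\mathcal R$ in the plane. Two positive sectors are joined by a loop through $\{v>0\}$ and the outer side of $J$. Two negative sectors that separate them are joined likewise along $\sigma J$. The two loops cross exactly once, at $o$, which is impossible.
\end{proof}

\section{Alexandrov embedded cylinders}

A {\em $K$-cylinder} is an immersion $Y(x,y)$ of $(\R/\Z)\times\R$ in some $\Nil(\tau)$, $0\leq\tau\leq1$, such that the form $Y^*(dw,\eta)$ has $C^3$ norm at most $K$, the induced metric is at least $K^{-1}(dx^2+dy^2)$, and the mean curvature is at least $K^{-1}$. The mean curvature need not be constant. We say that $Y$ is {\em filled} if it extends to an immersion $\Phi$ of a connected $3$-manifold $\Omega$ bounded by the cylinder, so that: the induced metric is complete; the mean curvature vector points inwards; a compact subset of $\Omega$ separates the two ends of the cylinder. For results related to the next lemma see \cite{MT,HKS}.

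\begin{lemma}\label{fill}
\begin{itemize}
\item[(i)] A limit of filled $K$-cylinders, uniform on compact sets, is filled.
\item[(ii)] There is $\varepsilon(K)>0$ with the following property. If $Y$ and $\tilde Y$ are $K$-cylinders whose constants $\tau$ and whose forms $Y^*(dw,\eta)$, $\tilde Y^*(dw,\eta)$ differ by less than $\varepsilon(K)$, and $Y$ is filled, then $\tilde Y$ is filled.
\end{itemize}
\end{lemma}
\begin{proof}
We first prove three estimates for a filled $K$-cylinder. All bounds depend only on $K$.

{\em The boundary has a collar of uniform width.} Shortest paths in $\Omega$ have bounded geodesic curvature \cite{ABB}. So $\Phi$ is injective on balls of a uniform radius, in which the boundary consists of disjoint graphs with bounded derivatives. If the collars became arbitrarily thin, two such graphs would converge to tangent surfaces, one on each side of the other, with mean curvature vectors pointing at each other. This is impossible. Thus $\Omega$ has bounded geometry.

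{\em Every point is at bounded distance from the boundary.} Otherwise $\Omega$ contains a copy of the ball bounded by the rotational sphere of mean curvature $1/2K$ (see \cite{To}). Moving it until it first touches the boundary contradicts the maximum principle.

{\em Boundary points at bounded distance in $\Omega$ have bounded difference in $y$.} Minimize the perimeter among the subsets of $\Omega$ with trace $\{y<y_0\}$. The boundary is a barrier, so we obtain a separating minimal surface $\Sigma_{y_0}$ bounded by the circle $y=y_0$. It has finite area, and so it is compact. Translate $Y(0,y_0)$ to the origin. The generator of the dilations $(w,u)\mapsto(e^tw,e^{2t}u)$ has tangential divergence
\begin{equation}\label{dil}
3-\langle N,E_3\rangle^2\geq2
\end{equation}
on any surface. Hence $\Sigma_{y_0}$ has no closed components and has bounded area. By monotonicity it has bounded diameter. A path from height $y_1$ to height $y_2$ meets every $\Sigma_{y_0}$ in between. So the collar of this portion of the cylinder lies in a bounded neighborhood of the path, and its volume bounds $|y_1-y_2|$.

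Now (i) follows by taking a pointed limit of the manifolds $\Omega$. By the third estimate the limit has no other boundary component, and its two ends are still separated.

For (ii), the estimates give a smooth function $\hat y$ on $\Omega$, with bounded gradient, such that each $p$ is at bounded distance from the boundary point $(0,\hat y(p))$. Put
$$
\tilde\Phi(p)=\tilde Y(0,\hat y(p))\cdot\big(Y(0,\hat y(p))^{-1}\,\Phi(p)\big),
$$
where each product is taken in the corresponding group. For small $\varepsilon$ this is an immersion inducing almost the same metric as $\Phi$. On the boundary it is uniformly $C^1$ close to $\tilde Y$, and we make it equal to $\tilde Y$ by a small change in the collar.
\end{proof}

A {\em configuration} consists of $\omega\in(0,\pi)$, spectral data $(D,C,S,L)$ with $|D_{n-1}|=1$, and a regular torus $\T$ with determinant $D$. We do not require $Z=0$. Instead we close the surfaces by a shear, setting
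$$
Y_\xi(x,y)=X_\xi((x+iy)L)-(0,Zx),\qquad \xi\in\T.
$$
The {\em size} of a configuration is the largest of $1$, $|\log|L||$ and the numbers $|\im\theta|$ at the zeros of $D$. Suppose that the degree and the size are bounded and that $\omega$ stays away from $\pi$. Then the potentials stay in a compact set of potentials. So the $Y_\xi$ are $K$-cylinders, for a fixed $K$, as soon as $|Z|$ is below a fixed threshold. A configuration is {\em filled} if all its $Y_\xi$ are filled $K$-cylinders for some $K$.

\begin{lemma}\label{open}
Let the $Y_\xi$, $\xi\in\T$, be $K$-cylinders and let one of them be filled. Then the configuration is filled. So is every configuration with $(\omega,L)$ close enough to the given pair and with torus in a small enough neighborhood of $\T$. Here $\T$ may first be multiplied by a factor $f=f^*$, with $L$ rescaled accordingly.
\end{lemma}
\begin{proof}
By Lemma~\ref{torus} nearby orbits in $\T$ stay uniformly close. So the first claim follows from Lemma~\ref{fill}(ii) and connectedness.

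To a curve $\gamma(y)$ in $\T$ we associate the map $Y^\gamma(x,y)=\phi(y)\,Y_{\gamma(y)}(x,0)$, where $\phi^{-1}\phi_y=\partial_yY_{\gamma(y)}(0,0)$. If $\gamma$ is an orbit $y\mapsto\xi(iyL)$, this is $Y_\xi$. Now project an orbit $\tilde\xi(iy\tilde L)$ of the nearby configuration onto $\T$. The result is an orbit of $\T$ translated by a vector $e(y)$, whose derivatives of order $1$ to $4$ are uniformly small. Cut off $e_y$ outside a long interval, so that $e$ becomes bounded. The curves given by $te$, $0\leq t\leq1$, then yield a uniformly continuous path of $2K$-cylinders. They are all filled, by Lemma~\ref{fill}(ii). We remove the cutoff by Lemma~\ref{fill}(i). The resulting cylinder is uniformly close to $Y_{\tilde\xi}$ in the sense of Lemma~\ref{fill}(ii).
\end{proof}

We shall use the theorem of Korevaar--Kusner--Solomon \cite{KKS}: a properly Alexandrov embedded annulus of non zero constant mean curvature in $\R^3$ is an embedded Delaunay unduloid, possibly a round cylinder. For this formulation see also \cite{GKS}.

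\begin{lemma}\label{euclid}
Let $\omega=0$, and let $\xi$ be a potential such that $\xi(z)$ and $X_\xi$ have period $L$ and the cylinder $Y_\xi$ is filled. Then, for some $\kappa\in(0,1]$,
\begin{equation}\label{delaunay}
\tfrac12\tr F(L)=-\cos\big(\pi\sqrt{1-\kappa\sin^2\theta}\,\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $V$ be the volume between $\Sigma_{y_1}$ and $\Sigma_{y_2}$, and let $\mathcal A$ be the area of the cylinder between them. By \eqref{hopf} the Hopf differential is a non zero constant, so the principal curvatures $k_1>k_2$ stay apart. The argument of Montiel--Ros \cite{MR}, with $H=1$, gives for a fixed $\varepsilon>0$
$$
V\leq\iint_0^{1/k_1}(1-tk_1)(1-tk_2)\,dt\,d\mathcal A+O(1)\leq(\tfrac13-\varepsilon)\mathcal A+O(1).
$$
The divergence theorem for the position vector gives
$$
2\mathcal A-6V=\langle\mathbf F,Y_\xi(0,y_2)-Y_\xi(0,y_1)\rangle+O(1),
$$
where $\mathbf F$ is the flux through a meridian. Hence $Y_\xi$ and its filling are proper, and $Y_\xi$ is an unduloid.

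For $\omega=0$, conjugation by $\diag(\sin\theta,1)$ turns $A$ into $\sin\theta\,(\lambda X_z\,dz+\lambda^{-1}X_{\bar z}\,d\bar z)$, with $\R^3=\mathfrak{su}(2)$. So the trace is unchanged by rotations, and we may take the axis vertical. Along a neck $w=\varrho e^{it}$, $0<\varrho\leq1/2$, we have $\alpha=-\varrho\sin^2\theta\,dt$ and $\beta=i\varrho e^{it}\cos\theta\,dt$. The gauge $\diag(e^{it/2},e^{-it/2})$ makes $A$ constant, with determinant $\frac14-\varrho(1-\varrho)\sin^2\theta$. This gives \eqref{delaunay} with $\kappa=4\varrho(1-\varrho)$.
\end{proof}

\section{Deformations of the spectral data}

We deform spectral data by Schiffer variations of the sphere of $\Lambda$. Choose finitely many points $\theta_j$, forming a set invariant under conjugation. Take small disjoint discs $U_j$ around them, such that $C'$ and $1-C^2$ have no zeros in $\bar U_j\setminus\{\theta_j\}$. Let $f_j$ be holomorphic functions close to $C$ near $\bar U_j$, compatible with conjugation. Near $\partial U_j$ the equation $f_j\circ\chi_j=C$ defines a conformal map $\chi_j$ close to the identity.

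Glue the discs back by the maps $\chi_j$ and uniformize the resulting sphere, preserving $\Lambda=0$, $\Lambda=\infty$ and the marked point $\theta=0$. The function $C$ outside the discs and the $f_j$ inside them define a function $\tilde C=\tilde C^*$. Outside the discs $\tilde C\circ h=C$, where $h$ is conformal and close to the identity. The second marked point $\omega$ goes to a point $\tilde\omega$.

If $C(\theta_j)=\pm1$, we write $1\mp C=e\,d\,s^2$ on $U_j$. Here $e$ has no zeros, and $d$, $s$ are the monic polynomials in $\theta$ with the zeros of $D$, $S$ in $U_j$. We always choose
$$
1\mp f_j=e\,\tilde d\,\tilde s^2,
$$
with $\tilde d\tilde s^2$ close to $ds^2$ and of the same degree, and with $\tilde s(0)=0$ if $0\in U_j$. Let $\tilde D$ have the zeros of the $\tilde d$ and the zeros of $D$ outside the discs. Then $(1-\tilde C^2)/\tilde D$ is a square $\tilde S^2$. The last condition in \eqref{data} says that $\pm C$ is the cosine of an odd function of $\lambda$ with a simple pole at $\infty$. This property is preserved, and it determines $\tilde L$. We call this operation a {\em surgery}.

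A surgery depends continuously on $C$ and on the $f_j$. If the discs lie in $|\im\theta|<1/4$, it increases the size at most by
$$
\|h-\theta\|=\sup\{|h(\theta)-\theta|\colon|\im\theta|\geq1/2\}.
$$
Suppose that $0$ is outside the discs and $f_j=C+t\varphi_j+o(t)$. The uniformizing map depends differentiably on the gluing maps, so $h=\theta+tv+o(t)$. Differentiating the definition of $\tilde C$, we see that $v$ is $\pi$-periodic and bounded at $\pm i\infty$, that $v(0)=0$, and that $v+\varphi_j/C'$ extends holomorphically to $U_j$. If there is only a simple pole, at $\theta_j\in(0,\omega)$, then $v$ is a multiple of
\begin{equation}\label{W}
W_{\theta_j}(\theta)=\frac{\sin\theta\,\sin(\omega-\theta_j)}{\sin\omega\,\sin(\theta-\theta_j)},\qquad W_{\theta_j}(\omega)=1,\qquad W_{\theta_j}'(0)=\cot\omega-\cot\theta_j .
\end{equation}
This function has positive residue.

\begin{lemma}\label{moves}
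Start from a configuration with generic $D$, and change $\omega$ and the spectral data continuously in one of the following ways:
\begin{itemize}
\item[(a)] $D$ stays generic;
\item[(b)] a reversed gap shrinks to a point and becomes a pair of non real zeros, or vice versa;
\item[(c)] a gap which is not reversed shrinks to a point, and the double zero is transferred from $D$ to $S^2$;
\item[(d)] the inverse of {\rm(c)}, at a zero of $S$ interior to a band.
\end{itemize}
Then the regular torus can be continued, $r$ and $m$ vary continuously, and the initial and final values of $\iota$ agree. If the first configuration is filled and all the cylinders are $K$-cylinders, then the last configuration is filled.
\end{lemma}
\begin{proof}
A root of $\xi$ is a multiple zero of $D$. So in case (a) Lemma~\ref{torus} applies along the path. Being filled is open by Lemma~\ref{open}, and closed by Lemmas~\ref{fill}(i) and~\ref{open}.

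In the other cases $D$ has, at one instant, a double zero $\theta_1\in(0,\omega)$ and is positive on both sides of it. As $a^2\geq D$, there are two possibilities. Either $a(\theta_1)\neq0$, or $a$ changes sign at $\theta_1$ and $b(\theta_1)=0$. Each of them defines an open and closed subset of the fiber.

In case (b) the first possibility holds. So the limit is still a regular torus, and we argue as in (a). One reversal is exchanged for one zero in the disc. In case (c) the second possibility holds, and we divide by $\sin(\theta-\theta_1)$. We get a regular torus of degree $n-1$, which is filled by Lemmas~\ref{fill}(i) and~\ref{open}. The other reversals are unchanged.

In case (d), $\sin(\theta-\theta_1)\,\T$ is a component of its fiber. We must show that the nearby fibers with a small gap have points close to it. Choose $\xi\in\T$ with $b(\theta_1)\neq0$. This is possible by \eqref{lax}, since $a(\theta_1)\neq0$ and $\beta\neq0$. For $(ia\,|\,b)$ near $\xi$ and $\theta_2$ near $\theta_1$, put $f=\sin(\theta-\theta_2)$. Then
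$$
\det\big(ifa\,\big|\,(f+i\sqrt t\,f')\,b\big)=f^2(a^2+\rho\,bb^*)+t\,\rho f'^2\,bb^* .
$$
At $t=0$ the right side is a submersion in $(a,b,\theta_2,t)$, so it takes all nearby values. Those with a gap near $\theta_1$ have $t>0$. This gives a regular torus close to $\sin(\theta-\theta_1)\,\T$, whose new gap is not reversed. It is filled by Lemma~\ref{open}, and we continue as in (a).
\end{proof}

Along a path of surgeries $\tilde r\circ h$ is continuous and has constant cosine. Hence, outside the discs,
\begin{equation}\label{transport}
\tilde r\circ h=r,\qquad\text{and}\qquad \tilde m=m/h'(0)\quad\text{if $0$ is outside the discs}.
\end{equation}

Fix $\omega_0\in(0,\pi)$ and integers $\iota_0$ and $n_0\geq\iota_0+3$. A sequence of filled configurations with generic $D_k$ is {\em admissible} if the sizes are bounded, $\omega_k$ converges to some $\omega\leq\omega_0$, and
$$
Z_k\to0,\qquad m_k\,r_k(\omega_k)<0,\qquad \iota=\iota_0,\qquad n\leq n_0.
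$$
Its size is the upper limit of the sizes. We pass to subsequences freely, so that the potentials, $L_k$ and $m_k$ converge. Then $C_k\to C=\frac12\tr F(L)$. The function $C$ is not constant, by the estimate for $G$ in Lemma~\ref{period}. We choose the discs for $C$ and use them for all $C_k$ with $k$ large.

\begin{proposition}\label{step}
There is a constant $K_0$, depending only on $\omega_0$, with the following property. Given an admissible sequence with limit $\omega>0$, there is one with limit $\tilde\omega<\omega$ whose size is larger at most by $K_0(\omega-\tilde\omega)$.
\end{proposition}
\begin{proof}
The functions $r_k$ are equicontinuous, because their cosines converge uniformly. Their limit $r$ is piecewise monotone, and $m\sin\omega+r(\omega)=0$. All the changes below keep $|Z|$ as small as we wish, so Lemma~\ref{moves} applies with a fixed $K$.

Suppose that a gap of $D_k$ shrinks, as $k\to\infty$, to a point of $(0,\omega)$. We remove it by (b) or (c), with a surgery that tends to the identity. If $m\neq0$ we do the same at $\omega$. In this case $1-C$ has exactly a double zero at $0$, so $D_k$ has no zeros near $0$ and $r'(0)=m$.

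{\em Free points.} We call $\theta_1\in(0,\omega)$ {\em free} in each of the following cases:
\begin{itemize}
\item[(1)] $C'(\theta_1)=0$ and $|C(\theta_1)|\neq1$;
\item[(2)] $|C|\leq1$ near $\theta_1$, and $1-C^2$ vanishes there to order $2l\geq4$;
\item[(3)] $|C|\leq1$ near $\theta_1$, $1-C^2$ vanishes there to order $2l=2$, and $r$ has a local extremum.
\end{itemize}
Since $|C|\leq1$ at $0$ and $\omega$, each component of $\{|C|>1\}$ contains a free point. Hence each maximal interval on which $r$ is constant contains one. A strict local extremum of $r$ in $(0,\omega)$ is also free.

At a free point, and for small $t$ of either sign, there is a surgery on the $C_k$, made of the moves (a) and (b), whose limit has $h=\theta+tW_{\theta_1}+o(t)$ and is continuous in $t$. In case (1), if $C-C(\theta_1)$ vanishes to order $l$, we add a real multiple of $(\theta-\theta_1)^{l-2}$. In cases (2) and (3) the polynomial $d$ has no real zeros. We move the zeros of $ds^2$ to points $\theta_1+\varepsilon\zeta_i$ with $\sum\zeta_i=0$, so that
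$$
\tilde d\tilde s^2=(\theta-\theta_1)^{2l}-\tfrac12\varepsilon^2\Big(\sum\zeta_i^2\Big)(\theta-\theta_1)^{2l-2}+O(\varepsilon^3).
$$
Then $t$ is a positive multiple of $\varepsilon^2\sum\zeta_i^2$. In case (2) we obtain both signs while keeping the zeros of $\tilde d$ simple and non real: take the $\zeta_i$ imaginary, or in pairs close to $l$ distinct real points. In case (3) $s$ is constant, since otherwise $r$ would be monotone near $\theta_1$. So $d$ is quadratic, and we take $\zeta_i=\pm i$ or, using (b), $\zeta_i=\pm1$.

If $m=0$, then $r(\omega)=0=r(0)$, so there is a free point. We use it with $t<0$. By \eqref{transport} and \eqref{Z} the new sequence is admissible, and $\tilde\omega=\omega+t+o(t)$. The size is controlled because
\begin{equation}\label{speed}
\|W_{\theta_1}\|\leq K_1\,\frac{\sin(\omega-\theta_1)}{\sin\omega},
\end{equation}
with $K_1$ universal, and $\sin\theta/\sin\omega$ is bounded for $0\leq\theta\leq\omega\leq\omega_0$.

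From now on $m\neq0$. The two signs are treated alike, so we assume $m>0>r(\omega)$. Besides surgeries with parameters $t_j$, we may first move the marked point $\omega$ to $\omega+\delta$, $\delta\leq0$, provided $r$ is strictly monotone just to the left of $\omega$. Then there are no gaps near $\omega$, so this is a move of type (a). Let $q$ be the left derivative of $r$ at $\omega$; it is finite because $|C|\leq1$ on both sides of $\omega$. By \eqref{W} and \eqref{transport}, in the limit and up to terms of higher order,
\begin{equation}\label{linear}
\begin{aligned}
\tilde\omega-\omega&=\delta+\textstyle\sum t_j,\\
E:=\tilde m\sin\tilde\omega+\tilde r(\tilde\omega)&=(m\cos\omega+q)\,\delta+m\sin\omega\,\textstyle\sum t_j\cot\theta_j .
\end{aligned}
\end{equation}
We need $E=0$ and $\tilde\omega<\omega$. The sign condition then holds automatically. If one of the free points used has $\cot\theta_j\neq0$, it is enough to solve $E=0$ to first order: the intermediate value theorem in $t_j$ then gives an exact solution.

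{\em Case A: there are two free points $\theta_1,\theta_2$.} Take $\delta=0$ and, for small $t<0$,
\begin{equation}\label{pair}
t_1=t\,\frac{\sin\theta_1\cos\theta_2}{\sin(\theta_1-\theta_2)},\qquad t_2=-t\,\frac{\sin\theta_2\cos\theta_1}{\sin(\theta_1-\theta_2)}.
\end{equation}
To first order $E=0$ and $\tilde\omega-\omega=t$. The map $s\mapsto\sin s\,W_s$ and its derivative are bounded in the norm $\|\cdot\|$, in terms of $\omega_0$ only. Hence $\|t_1W_{\theta_1}+t_2W_{\theta_2}\|/|t|$, which is a divided difference, is bounded as well.

Otherwise there is exactly one free point $\theta_1$, at which $r$ attains its maximum. After the maximum $r$ decreases strictly, so $q\leq0$, and $r$ vanishes at one point $\theta_2\in(\theta_1,\omega)$. This point is not free, so it is a double zero of $1-C$. Since $r_k$ changes sign near it, $S_k$ has a real zero there. Thus we can open a gap by (d), taking $\zeta_i=\pm1$. This gives $t_2W_{\theta_2}$ for $t_2\geq0$. Afterwards there are at most two gaps, so $n-1\leq\iota_0+2$ and the bound on the degree is kept. No other move raises the degree.

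{\em Case B: $\theta_1>\pi/2$.} Then \eqref{pair} has $t_2>0$, and we conclude as in Case A.

{\em Case C: $\theta_1<\pi/2$.} Take $\delta<0$, $t_2=0$, and solve $E=0$ for $t_1$. To first order,
$$
\tilde\omega-\omega=\frac{M\delta}{m\sin\omega\cot\theta_1}<0,\qquad \Big|\frac{t_1}{\tilde\omega-\omega}\Big|=\frac{|m\cos\omega+q|}{M},\qquad M=m\,\frac{\sin(\omega-\theta_1)}{\sin\theta_1}-q .
$$
The last ratio is at most $\max\{1,\sin\theta_1/\sin(\omega-\theta_1)\}$, so \eqref{speed} controls the size.

{\em Case D: $\theta_1=\pi/2$.} Take $t_1<0$, which gives $E=o(t_1)$. Now $\cot\theta_2<0$ and $m\cos\omega+q<0$. So $t_2>0$ lowers $E$ and $\delta<0$ raises it, both at first order. One of them restores $E=0$ with a correction $o(t_1)$, and \eqref{speed} applies again.
\end{proof}

\section{The main result}

\begin{theorem}\label{main}
There is no Alexandrov embedded torus of constant mean curvature in $\Nil(\tau)$. Consequently, a closed Alexandrov embedded surface of constant mean curvature and genus at most one is a rotational sphere.
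\end{theorem}
\begin{proof}
The second statement follows from the first and \cite{AR}. Suppose that such a torus exists. Comparison with a vertical cylinder, at a point where $|w|$ is largest, shows that $H>0$ for the inner normal. Let $\omega_0\in(0,\pi)$ be the corresponding angle.

{\em Step 1: the initial configuration.} Among the Alexandrov embedded tori with this angle, and their potentials given by Proposition~\ref{finite}, choose $\xi$ of least degree $n$. It has no roots. Let $\T$ be the component of its fiber that contains it. By Lemma~\ref{period}, applied to two generators of the lattice, every element of $\T$ gives a closed torus. The collar estimate in Lemma~\ref{fill} holds for these tori too, so being Alexandrov embedded is locally constant on $\T$. By the choice of $n$, no element of $\T$ has a root. Thus $\T$ is a regular torus, and $\iota(\xi)\geq2$ by Proposition~\ref{two}.

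By \eqref{dil} there are no closed minimal surfaces in $\Nil(\tau)$. A compact $3$-manifold with strictly mean convex boundary and no closed minimal surfaces is a handlebody \cite{MSY}. So our torus bounds a solid torus. Let $L$ be the period of its meridian. The universal cover of the solid torus fills $Y_\xi$, and we obtain a filled configuration with $Z=0$.

We perturb it by arbitrarily small surgeries. We separate the multiple zeros of $D$. We also arrange that $D$ is positive at both marked points, that $S(\omega)\neq0$, and that the zero of $S$ at $0$ is simple. If $m\neq0$, the inequality $m\,r(\omega)<0$ holds by \eqref{Z} and persists. If $m=0$, then $a(0)$ or $S'(0)$ vanishes, and we choose its new sign so that the inequality holds. By Lemmas~\ref{torus} and~\ref{open} the new configurations are filled, and they have $\iota\geq2$. We thus get an admissible sequence with limit $\omega_0$, some $\iota_0\geq2$, $n_0=n+2$ and some size $s_0$.

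{\em Step 2: passage to $\R^3$.} Consider the $\omega\in[0,\omega_0]$ which are limits of an admissible sequence of size at most $s_0+K_0(\omega_0-\omega)$. This set contains $\omega_0$ and is closed, by a diagonal argument. By Proposition~\ref{step} its minimum is $0$. So there is an admissible sequence with $\omega_k\to0$.

A limit of its cylinders has constant mean curvature in $\R^3$, and it is filled by Lemma~\ref{fill}(i). Hence $C$ is given by \eqref{delaunay}. In $0<|\Lambda|\leq1$ the function $1-C^2$ has exactly the following zeros:
\begin{itemize}
\item[(i)] a zero of order four at $\theta=0$;
\item[(ii)] a zero at $\kappa\sin^2\theta=1$, which is simple and interior if $\kappa<1$, and double and on the circle if $\kappa=1$;
\item[(iii)] interior double zeros at $1-\kappa\sin^2\theta=j^2$, $j\geq2$.
\end{itemize}
The zeros of $D_k$ converge to these points. We count their contributions to $\iota$.

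{\em Step 3: the count.} Near (i), which attracts the whole interval $[0,\omega_k]$, the function $D_kS_k^2$ has four zeros. Two of them are at $\theta=0$. Here $r_k$ is small and $m_k\,r_k(\omega_k)<0$, so $\sin r_k=\hat\nu S_k$ changes sign in $(0,\omega_k)$. Therefore the other two zeros come from a zero of $S_k$, or they bound a gap across which $a$ changes sign. In both cases they contribute nothing to $\iota$.

The point (ii) contributes at most one zero in the open disc.

Near a point (iii), $D_k$ has two zeros or none. Suppose that it has two. We move them apart to fixed distinct positions, by a path of small surgeries of type (a). Along these paths $1-\tilde C_k^2$ keeps a double zero at $0$ and two more zeros that tend to $0$. Hence $\tilde m_k\to0$ and $\tilde r_k(\tilde\omega_k)=o(\tilde\omega_k)$, and $\tilde Z_k\to0$ uniformly by \eqref{Z}. So the new configurations are filled, and their limit again satisfies \eqref{delaunay}. But now $1-\tilde C^2$ has two simple zeros in the disc, contrary to the list above.

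It follows that $\iota_0\leq1$, which contradicts Step 1.
\end{proof}

\begin{remark}
The genus enters through the commutativity of the monodromy in Proposition~\ref{finite}. For this reason the proof gives no information on surfaces of genus at least two.
\end{remark}

\end{document}
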